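# Exponential Hardness of Approximation for Geometric Bin Packing and Knapsack Problems in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We begin by carrying the slack-function method for capacitated set cover over to the packing of $d$-dimensional boxes into unit cubes. An algorithm that maximizes the volume packed into one cube with ratio $\rho$ yields a bin packing algorithm with asymptotic ratio $\rho d\ln 2+1$.

We then ask whether a ratio polynomial in $d$ is attainable at all. We prove that there is a constant $c>0$ such that, for every sufficiently large fixed $d$, it is NP-hard to approximate $d$-dimensional bin packing with asymptotic ratio below $2^{cd}$.

Thus the best polynomial-time ratio is $2^{\Theta(d)}$ unless P = NP. The best published lower bound for fixed $d$ was $1+1/2196$.

Lastly, we deduce exponential lower bounds for strip packing and for geometric knapsack, whether the profit of a box is one or its volume.

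## 1 Introduction

This paper concerns the effect of the dimension on the approximability of geometric packing problems.

In *$d$-dimensional bin packing*, axis-parallel boxes are to be translated, without overlap, into as few unit cubes as possible. In *geometric knapsack* there is one cube, and the profit of the packed boxes is maximized. We treat $d$ as a constant, so an algorithm may spend time $n^{f(d)}$ on $n$ boxes, for any function $f$.

Caprara [6] achieved the asymptotic ratio $T_\infty^{d-1}+\varepsilon$ for bin packing, where $T_\infty\approx1.691$. This has been improved to $1.406$ for $d=2$ [3] and to about $2.54$ for $d=3$ [12]. All known general bounds are exponential in $d$.

The lower bounds are far weaker. There is no asymptotic approximation scheme for $d=2$ [2], and the ratio $1+1/2196$ cannot be beaten there unless P = NP [7]. To our knowledge, nothing better has been published for any fixed $d$. Ray and Sandeep [14] proved hardness $d^{1-\varepsilon}$ when $d$ is part of the input and left the case of fixed $d$ open. Closing the gap is one of the ten open problems in the survey [8].

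We show that the exponential dependence is necessary unless P = NP. The reduction is deterministic.

Section 3 follows the treatment of capacitated set cover by Berman, Karpinski and Lingas [4]. They separate the question of which elements are compatible from the question of capacity. They pay for capacity with a slack function, and they handle the troublemaking elements in a preliminary phase that calls a knapsack algorithm.

Applied to boxes, this scheme reduces bin packing to knapsack at the cost of a factor $O(d)$. This shows that hard instances must have very thin sides, and it later transfers our lower bound to volume maximization.

Our hard instances resemble capacitated covering problems, with some coordinates expressing compatibility and the others capacity. By [4], a single scalar capacity adds only a constant to the ratio. Our instances have $\Theta(d)$ capacities that cross one another. After a few troublemakers are set aside, the losses caused by these capacities multiply.

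Proving this requires several tools. The encoding of compatibility by short, long and full sides comes from [14]. We make it enforce equalities by means of the bound on the Sperner capacity of the cyclic triangle [5]. The analysis of these equalities adapts the direct product tests of Impagliazzo, Kabanets and Wigderson [10]; see [9] for such tests with exponentially small soundness.

**Organization:** Section 2 fixes notation and records three known facts. Section 3 reduces bin packing to knapsack. Section 4 turns three-dimensional matching into a system of consistency tests. Section 5 realizes the tests by boxes and derives the lower bounds. The probabilistic analysis of the tests is in Appendix A.

## 2 Preliminaries

We write $[m]=\{1,\ldots,m\}$, and $x_J$ for the restriction of a vector $x$ to an index set $J$. A placed box is a product of half-open intervals. Two placed boxes are disjoint exactly when their intervals are disjoint in some coordinate. An algorithm has *asymptotic ratio* $\rho$ if it uses at most $\rho\,\mathrm{OPT}+o(\mathrm{OPT})$ bins.

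An instance of three-dimensional matching consists of disjoint sets $X_1,X_2,X_3$ of size $\nu$ and of $z$ triples from $X_1\times X_2\times X_3$. The only external result that our proofs need is the following.

**Petrank's theorem** [13]. *There are constants $B$ and $\kappa_0>0$ such that, among the instances in which every element lies in at least one and at most $B$ triples, it is NP-hard to distinguish those with $\nu$ disjoint triples (yes-instances) from those with at most $(1-\kappa_0)\nu$ disjoint triples (no-instances).*

Note that $z\le B\nu$. We also use the greedy construction of codes.

**Lemma 1.** *For all integers $K\ge2$ and all $\gamma\in(0,1)$ there is $Q$ such that, for every $k$, there are $K^k$ words in $[Q]^k$ any two of which agree in fewer than $\gamma k$ places.*

**Proof.** Each chosen word excludes at most $2^kQ^{(1-\gamma)k}$ words, so $Q^\gamma\ge2K$ suffices. ∎

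For distinct $a,a'\in\mathbb F_3^m$, draw an arc $a\to a'$ if $a'-a\in\{0,1\}^m$.

**Lemma 2** ([5]). *A set $A\subseteq\mathbb F_3^m$ that induces no directed cycle has at most $2^m$ elements.*

**Proof.** The multilinear polynomial $f_a(y)=\prod_i(y_i-a_i-2)$ is nonzero exactly when $y=a$ or $a\to y$. In a topological order of $A$, the matrix $(f_a(a'))$ is triangular with nonzero diagonal. Hence the $f_a$ are linearly independent in a space of dimension $2^m$. ∎

## 3 From knapsack to bin packing

Round every side of a box up to a power of two, and let the *slack* of the box be the resulting increase in volume. For a set $A$ of boxes, write $v(A)$ for the total volume and $s(A)$ for the total slack. Then

① $v(A)+s(A)\le2^dv(A)$;

② $A$ can be packed in polynomial time into at most $v(A)+s(A)+2^d-1$ bins.

Property ① is immediate. We prove ② for the rounded boxes by induction on $d$. For $d=0$, every box has volume one and takes its own bin.

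For $d\ge1$, group the boxes by their last side $2^{-i}$ and pack each group in dimension $d-1$. Every bin so obtained is a shelf of height $2^{-i}$. The total height of the shelves is at most $v(A)+s(A)+2(2^{d-1}-1)$. Since the heights are powers of two, First Fit Decreasing stacks the shelves so that all bins but one are full. This proves ②.

As in [4], we precede this procedure with a phase that forms better bins. Suppose that we can maximize the volume packed into one bin with ratio $\rho$. Each application to the remaining boxes removes at least a $1/(\rho\,\mathrm{OPT})$ fraction of their volume.

After $\lceil\rho d\ln2\cdot\mathrm{OPT}\rceil$ applications, the remaining volume is at most $2^{-d}\mathrm{OPT}$. By ① and ②, another $\mathrm{OPT}+2^d-1$ bins suffice. We can try every possible number of applications, so we have proved the following.

**Theorem 1.** *If the volume packed into one $d$-dimensional bin can be maximized in polynomial time with ratio $\rho$, then a packing into at most $(\rho d\ln2+1)\mathrm{OPT}+2^d$ bins can be found in polynomial time.*

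The logarithmic saving here is the one familiar from the Round-and-Approx method [1].

If all sides are bounded below by a constant, a bin holds a bounded number of boxes and exhaustive search gives $\rho=1$. An exponential lower bound must therefore use sides that shrink as the instance grows.

## 4 From matchings to consistency tests

### 4.1 Tables

We first restate the matching problem as the search for a table with prescribed projections. Exact problems of this kind are known to be NP-hard [11].

A *table* has $z$ rows and four columns, with arbitrary entries. There are four *views*: $V_0=\{1,2,3\}$, and $V_j=\{j,4\}$ for $j=1,2,3$.

View $j$ has a collection $M_j$ of $z$ *records*. The *value* of a record $x$ consists of an entry $x[\ell]$ for each $\ell\in V_j$. Different records may have equal values.

- $M_0$ has one record for each triple.
- For $j\ge1$ and each $u\in X_j$, the collection $M_j$ has one record of value $(u,1)$ and $\deg(u)-1$ records of value $(u,0)$. Here $\deg(u)$ is the number of triples containing $u$.

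A *flag* is one of the nine pairs $(j,\ell)$ with $\ell\in V_j$.

Given a table $G$ and a view $j$, let $a_v$ count the rows whose restriction to $V_j$ is $v$. Let $b_v$ count the records of value $v$ in $M_j$. Put
$$\mathrm{fit}(G,j)=\frac1z\sum_v\sqrt{a_vb_v}=1-\frac1{2z}\sum_v\bigl(\sqrt{a_v}-\sqrt{b_v}\bigr)^2 .$$

**Lemma 3.** *For a yes-instance, there is a table whose rows can, for each $j$, be matched bijectively to records of $M_j$ that agree with them on $V_j$. For a no-instance and any table $G$, the average of $\mathrm{fit}(G,j)$ over the nine flags $(j,\ell)$ is at most $1-\kappa$, where $\kappa=\kappa_0/(36B^2)$.*

**Proof.** For a yes-instance, list the triples. Write 1 in the fourth column for those of a perfect matching and 0 for the others.

For a no-instance, match as many rows as possible to agreeing records of $M_j$. This leaves $\Delta_j=\sum_v\max(0,b_v-a_v)$ rows unmatched, and equally many records.

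At least $\nu-\sum_j\Delta_j$ rows are matched to a record $(u,1)$ of $M_1$ and are also matched in the other three views. These rows are pairwise disjoint triples. Hence $\sum_j\Delta_j\ge\kappa_0\nu\ge\kappa_0z/B$.

For integers $0\le a<b\le B$ we have $(\sqrt b-\sqrt a)^2\ge(b-a)/(4B)$. Thus $\mathrm{fit}(G,j)\le1-\Delta_j/(8Bz)$. Every view occurs in at least two of the nine flags, and the bound follows. ∎

### 4.2 Four tests

To raise the loss $1-\kappa$ to a power, we use $m$ copies of the table problem, called *levels*. Let $R$ be a positive integer, the intended number of bins.

A *state* $w$ gives each level $i\in[m]$ a flag $(j_i,\ell_i)$ and a bit $s_i$. There are $18^m$ states. We write $J=\{i:s_i=1\}$.

A *label* for $w$ is a pair $(t,x)$ with a *tag* $t\in[R]$ and records $x_i\in M_{j_i}$ for $i\in[m]$. A *position* is a vector $\tau\in[z]^m$ of row numbers.

Each test extracts a question from the state and an answer from the label. The question determines a set of levels, its *support*.

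| Test $e$ | Question | Support | Answer |
|---|---|---|---|
| 0 | $(j_1,\ldots,j_m)$ | $[m]$ | $(t,x)$ |
| 1 | $w$ | $J$ | $(t,x_J)$ |
| 2 | $w$ | $[m]\setminus J$ | $x_{[m]\setminus J}$ |
| 3 | $(J,\ell_J)$ | $J$ | $(x_i[\ell_i])_{i\in J}$ |

For a yes-instance, the *honest label* with tag $t$ at $(w,\tau)$ takes $x_i$ to be the record of $M_{j_i}$ matched to row $\tau_i$ in Lemma 3. For fixed $w$ and $t$, this is a bijection between the positions and the labels with tag $t$. An honest answer depends only on the tag, the question, and the restriction of $\tau$ to the support.

A *consistent family with frozen set* $Z\subseteq[m]$ is a set of triples (state, position, label), all with the same $w_Z$ and $\tau_Z$, such that:

(a) two members with the same state and label have the same position;

(b) in each test, two members with the same question and the same position on its support have the same answer.

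**Lemma 4.** *There are constants $\eta\in(0,1/2]$ and $m_0$, depending only on $\kappa$, with the following property. For a no-instance, $m\ge m_0$ and $|Z|\le m/2$, every consistent family with frozen set $Z$ has at most $2^{-\eta m}(18z)^{m-|Z|}$ members.*

The proof, given in Appendix A, shows that a large family must read most of its records from tables. Condition (a) then costs it a constant factor on each of linearly many levels.

## 5 From consistency tests to boxes

### 5.1 The instance

Choose $\gamma\in(0,1/16]$ so that, for every $m$, at most $2^{\eta m/4}$ subsets of $[m]$ have size at most $8\gamma m$. Choose an integer $h\ge20/\eta$. Let $m\ge m_0$ be a multiple of $h$, and divide the levels into $m/h$ *blocks* of size $h$.

By Lemma 1, there are a constant $T$ and a map $\omega:\mathbb F_3^m\to\mathbb Z_T^m$ such that the images of distinct vectors agree on fewer than $\gamma m$ levels.

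A *type* is a tuple $(w,\alpha_0,\alpha_1,\alpha_2,\alpha_3,\sigma)$, where $w$ is a state, $\alpha_e\in\mathbb F_3^m$ and $\sigma\in\mathbb Z_T^m$. There are $N=(18\cdot81\cdot T)^m$ types.

The *line* $L_e$ of a type in test $e$ consists of:

- its question in test $e$;
- the three vectors $\alpha_{e'}$ with $e'\ne e$;
- the vector equal to $\sigma$ on the support of the question and to $\sigma-\omega(\alpha_e)$ elsewhere.

Each test has at most $N$ lines. By Lemma 1, we can encode them by words over a constant alphabet, with one letter per block, so that distinct lines of a test agree in fewer than a quarter of the blocks.

The *symbol* of a type at a block $I$ lists the letters of its four lines at $I$, the four vectors $\omega(\alpha_e)_I$, and $(w_I,\sigma_I)$. The number of possible symbols is a constant. Two symbols are *separated* if

(S1) they differ in each of the four letters, or

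(S2) they agree in all four vectors $\omega(\alpha_e)_I$ and differ in $(w_I,\sigma_I)$.

We create one box for every type and every label for its state, $RNz^m$ boxes in all. Represent the possible answers by distinct, equally spaced rationals in $[0,1/20)$, and let $\xi_e$ represent the answer of a box in test $e$. The box has the following sides.

1. In the *capacity coordinate* $(i,a)$, where $i\in[m]$ and $a\in\mathbb Z_T$, its side is $1/z$ if $\sigma_i=a$, and 1 otherwise.

2. In the *separation coordinate* $(I,y)$, where $I$ is a block and $y$ a symbol, its side is $2/5$ if its own symbol at $I$ is $y$. The side is $3/5$ if its own symbol and $y$ are separated, and 1 otherwise.

3. In the *comparison coordinate* $(e,I,a)$, where $a\in\mathbb F_3^I$, put $a'=(\alpha_e)_I$. Its side is
$$\begin{cases}2/5+\xi_e&\text{if }a'=a,\\ 1&\text{if }a'\ne a\text{ and }a-a'\in\{0,1\}^I,\\ 3/5-\xi_e&\text{otherwise.}\end{cases}$$

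The dimension is at most $Cm$ for an absolute constant $C$. For fixed $m$, the construction takes time polynomial in $z$ and $R$.

In the separation and comparison coordinates, we call the sides $2/5$ and $2/5+\xi_e$ *short*. All other sides there exceed $1/2$. A box has one short side for each block $I$ and one for each pair $(e,I)$, that is, $5m/h$ in total.

### 5.2 Yes-instances: $R$ bins

Put the boxes with tag $t$ into bin $t$. For every type and position $\tau$, take the box with the honest label and give it the interval $[(\tau_i-1)/z,\tau_i/z)$ in coordinate $(i,\sigma_i)$. In the separation and comparison coordinates, let the short sides start at 0 and the other sides end at 1.

Every box is placed exactly once, and boxes of the same type are disjoint. For two boxes of different types in one bin, one of three cases applies.

*All four vectors $\alpha_e$ agree.* Then $(w,\sigma)$ differs on some block. There (S2) holds, so the boxes are disjoint in a separation coordinate.

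*All four lines differ.* Then some block has all four letters different. There (S1) holds, with the same consequence.

*For some $e$, the lines $L_e$ agree and the vectors $\alpha_e$ differ.* The boxes have the same question in test $e$ and the same $\sigma$ on its support. If their positions differ on the support, they are disjoint in a capacity coordinate.

Otherwise they have the same $\xi_e$. Take a block $I$ on which their vectors $\alpha_e$ have different restrictions $a,a'$. The vectors $a-a'$ and $a'-a$ cannot both lie in $\{0,1\}^I$. So in one of the coordinates $(e,I,a)$ and $(e,I,a')$ their sides are $2/5+\xi_e$ and $3/5-\xi_e$, and the boxes are disjoint.

Hence $R$ bins suffice.

### 5.3 No-instances: $2^{\Omega(d)}R$ bins

Consider any feasible packing of one bin. The interval of a short side contains $1/3$ or $2/3$. Classify the boxes by recording, for each of their $5m/h$ short sides, whether it contains $1/3$. There are $2^{5m/h}\le2^{\eta m/4}$ classes.

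Fix one class. Two of its boxes that are short in the same coordinate overlap in that coordinate. So do any two boxes whose sides there exceed $1/2$.

In coordinate $(i,\sigma_i)$, a box contains exactly one point $(\tau_i-1)/z$ with $\tau_i\in[z]$. This defines its position $\tau$. Two boxes of the class with the same type overlap in all separation and comparison coordinates, so their positions differ.

**Lemma 5.** *Let $u,v$ be boxes of the class with the same line $L_e$ and with $\alpha_e(u)\to\alpha_e(v)$. Let $P$ be the support of their question, and let $K$ be the set of levels on which $\omega(\alpha_e(u))$ and $\omega(\alpha_e(v))$ agree. If their states agree on $K$ and their positions agree on $K\cup P$, then $\xi_e(u)\le\xi_e(v)$.*

**Proof.** By the definition of $L_e$, the vectors $\sigma(u)$ and $\sigma(v)$ agree exactly on $K\cup P$. Hence the boxes overlap in all capacity coordinates.

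Condition (S1) fails at every block, since the lines $L_e$ agree. Condition (S2) could hold only at a block contained in $K$, but there both $w$ and $\sigma$ agree. So the boxes overlap in all separation coordinates. They also overlap in the comparison coordinates of each $e'\ne e$, because they have the same $\alpha_{e'}$.

They are therefore disjoint in some coordinate $(e,I,a)$, in which exactly one of them is short. If it were $v$, the arc would give $u$ side 1. So it is $u$, and $(2/5+\xi_e(u))+(3/5-\xi_e(v))\le1$. ∎

A *grid point* is a vector $y\in[z]^{[m]\times\mathbb Z_T}$. A box *covers* $y$ if $y_{i,\sigma_i}=\tau_i$ for all $i$. Each box covers a $z^{-m}$ fraction of the grid points. At most one box of each type in the class covers a given grid point.

For a test $e$, group the types by their state and their line $L_e$. Every group has exactly one type for each of the $3^m$ values of $\alpha_e$. The boxes of a group that cover $y$ thus inherit the arcs of $\mathbb F_3^m$. Lemma 5 applies to all these arcs, so $\xi_e$ is constant on every directed cycle.

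Call a box *pinned* if, at some grid point that it covers, it lies on such a cycle for each of the four tests. Otherwise call it a *troublemaker*. We claim that the class contains

③ at most $4(2/3)^mNz^m$ troublemakers;

④ at most $2^{-3\eta m/4}Nz^m$ pinned boxes.

For ③, fix a grid point and a test. In each group, the boxes on no cycle form an acyclic set, so by Lemma 2 there are at most $2^m$ of them. Hence at most $4(2/3)^mN$ troublemakers cover the point. Averaging over the grid points gives ③.

For ④, choose for every pinned box $u$ a grid point and four cycles as in the definition. Let $u_e^-$ and $u_e^+$ be the predecessor and the successor of $u$ on the cycle of test $e$. Let $Z(u)$ be the set of levels on which, for some $e$, the word $\omega(\alpha_e(u))$ agrees with $\omega(\alpha_e(u_e^-))$ or with $\omega(\alpha_e(u_e^+))$. Then $|Z(u)|\le8\gamma m\le m/2$.

Divide the pinned boxes into families according to
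$$Z=Z(u),\qquad \alpha_0,\ldots,\alpha_3,\qquad\sigma,\qquad w_Z,\qquad\tau_Z .$$
We show that each family is consistent with frozen set $Z$. Condition (a) holds because each type and label gives only one box.

For (b), let $u,v$ be members with the same question in test $e$ and the same position on its support $P$. Then $v$ has the same line $L_e$ as $u$ and $u_e^\pm$, and
$$\alpha_e(u_e^-)\to\alpha_e(v)\to\alpha_e(u_e^+).$$

Consider either neighbour $u_e^\pm$. The set $K$ of Lemma 5 is contained in $Z$, so $v$, $u$ and the neighbour have the same state on $K$. On $K\cup P$, the box $u$ and the neighbour have the same $\sigma$, and they cover a common grid point. Their positions therefore agree on $K\cup P$, and the position of $v$ agrees with theirs. Lemma 5 gives
$$\xi_e(u)=\xi_e(u_e^-)\le\xi_e(v)\le\xi_e(u_e^+)=\xi_e(u).$$
This proves (b).

For a fixed $Z$, Lemma 4 now bounds the total size of the families by $2^{-\eta m}Nz^m$. There are at most $2^{\eta m/4}$ choices of $Z$, which proves ④.

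Since $\eta\le1/2$, we have $2/3\le2^{-\eta}$. Summing ③ and ④ over the classes, we find that a bin holds at most
$$5\cdot2^{-\eta m/2}Nz^m$$
of the $RNz^m$ boxes.

Given a large $d$, let $m$ be the largest multiple of $h$ with $Cm\le d$. Add coordinates in which all sides equal 1 until the dimension is $d$. This yields our main theorem.

**Theorem 2.** *There are constants $c>0$ and $d_0$ such that the following holds for every fixed $d\ge d_0$ and $R\ge1$. Given $n$ boxes in dimension $d$, it is NP-hard to distinguish the case that they fit into $R$ bins from the case that no bin holds more than $2^{-cd}n/R$ of them.*

*Consequently, unless P = NP, no polynomial-time algorithm for $d$-dimensional bin packing has asymptotic ratio below $2^{cd}$.*

For the last assertion, take $R$ large enough to absorb the lower-order term of the algorithm.

Properties ① and ② already give asymptotic ratio $2^d$, so the order of the exponent is correct.

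**Corollary 5.1.** *Unless P = NP, the infimum of the asymptotic ratios achievable in polynomial time for $d$-dimensional bin packing is $2^{\Theta(d)}$.*

In *strip packing*, the container has a unit cube as its base, and its height is minimized.

**Corollary 5.2.** *There is $c'>0$ such that, for all sufficiently large fixed $d$, none of the following admits a polynomial-time approximation with ratio $2^{c'd}$ unless P = NP:*

1. *geometric knapsack with unit profits;*
2. *geometric knapsack with profits equal to volumes;*
3. *strip packing, even asymptotically.*

**Proof.** Part 1 is Theorem 2 with $R=1$. Part 2 follows from Theorems 1 and 2.

For part 3, take the instances in dimension $d-1$ and give every box height 1. A packing into $R$ bins gives a strip of height $R$. Conversely, in a strip of height $H$, the vertical interval of each box contains exactly one integer. Grouping the boxes by this integer gives at most $\lceil H\rceil$ bins. ∎

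## 6 Concluding Remarks

Our constant $c$ is very small, and the reduction says nothing new about small dimensions. The correct base of the exponential remains unknown.

The proof uses linearly many coordinates with thin sides, while Theorem 1 gives ratio $O(d)$ when there are none. We do not know whether a polynomial ratio is possible when thin sides are confined to one coordinate.

## Appendix A: proof of Lemma 4

Put $n=m-|Z|\ge m/2$. From now on, "level" means a level outside $Z$. States and positions are completed on $Z$ by their frozen values.

By test 0, the label of a member depends only on its vector of views $j$ and its position $\tau$. Denote the records of this label by $x(j,\tau)$, choosing them arbitrarily if there is no such member. Call a pair (state, position) *present* if it occurs in the family. We must bound the fraction $\delta$ of the $(18z)^n$ pairs that are present.

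Choose $\beta\in(0,\kappa)$ so small that
$$\theta=\beta^{-\beta}\Bigl(1-\frac{\kappa-\beta}{4}\Bigr)<1,$$
and put $\lambda=\beta/144$.

For each level $i$, independently choose a uniform flag $(j_i,\ell_i)$, a uniform row $\tau_i$, and three fair bits $s_i,s_i',s_i''$. Define
$$J=\{i:s_i=1\},\qquad S=J\cup\{i:s_i'=0\},\qquad U=J\cup\{i\in S:s_i''=1\},$$
and let $W$ be the set of levels outside $S$. A level lies in $J$, $U\setminus J$, $S\setminus U$ and $W$ with probabilities $1/2$, $1/8$, $1/8$ and $1/4$, respectively.

Let $\mathcal E$ be the event that both $(j,\ell,s,\tau)$ and $(j,\ell,s',\tau)$ are present. By Cauchy–Schwarz, $\Pr[\mathcal E]\ge\delta^2$. It therefore suffices to prove
$$\Pr[\mathcal E]\le\max\Bigl\{\frac2\lambda\,5^{-\lambda n/2},\ \ 4e^{-\beta n/72},\ \ 2\theta^n\Bigr\}.\tag{1}$$
We assume that $\Pr[\mathcal E]$ exceeds the first two terms, and bound it by the third.

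**Step 1: predicting entries on $U$.** Call $\Gamma=(J,U,\ell_U,\tau_U)$ the *context*. Let $\mu(\Gamma)$ be the conditional probability, given $\Gamma$, that $(j,\ell,s,\tau)$ is present.

For each context with $\mu(\Gamma)>0$, draw one sample conditioned on $\Gamma$ and on being present. Let $g(\Gamma)$ be its vector of entries $(x_i[\ell_i])_{i\in U}$. For the other contexts, define $g(\Gamma)$ arbitrarily.

Let $\mathcal B$ be the event that $(j,\ell,s,\tau)$ is present and $x_i(j,\tau)[\ell_i]\ne g(\Gamma)_i$ for at least $\lambda n$ levels of $U$.

To bound its probability, draw two independent samples given a random context, without requiring them to be present. Given $U$ and the flags and positions of both samples, each level of $U$ lies in $J$ independently with probability $4/5$. The set of levels of $U$ on which their entries differ is fixed by these data, because $x(j,\tau)$ does not depend on $J$.

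If both samples are present, test 3 forces $J$ to avoid that set. So the probability that both are present and differ on at least $\lambda n$ levels is at most $5^{-\lambda n}$.

Average $\Pr[\mathcal B]$ over the choice of $g$. The contexts with $\mu(\Gamma)<5^{-\lambda n/2}$ contribute at most $5^{-\lambda n/2}$. The others contribute at most $5^{-\lambda n}/5^{-\lambda n/2}$. We can therefore fix $g$ with
$$\Pr[\mathcal B]\le2\cdot5^{-\lambda n/2}\le\lambda\Pr[\mathcal E].\tag{2}$$

**Step 2: predicting records outside $U$.** For each level $i\notin J$, define a table $G_i$. Its entry in row $r$ and column $k$ is $g(\Gamma')_i$, where $\Gamma'$ is obtained from $\Gamma$ by replacing $U$ with $U\cup\{i\}$ and setting $\ell_i=k$ and $\tau_i=r$. This table depends only on $J$, on $U\setminus\{i\}$, and on the restrictions of $\ell$ and $\tau$ to $U\setminus\{i\}$.

Call a level $i\notin J$ *wrong* if $G_i(\tau_i,\ell_i)\ne x_i(j,\tau)[\ell_i]$. On $U\setminus J$, this means disagreement with $g(\Gamma)$. By (2), the expected number of wrong levels in $U\setminus J$, given $\mathcal E$, is at most $\lambda n+n\Pr[\mathcal B]/\Pr[\mathcal E]\le2\lambda n$.

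For $i\in S\setminus J$, flipping $s_i''$ moves $i$ between $U\setminus J$ and $S\setminus U$. It affects neither $\mathcal E$ nor whether $i$ is wrong. Hence the number $Y$ of wrong levels in $S\setminus U$ also satisfies $\mathbb E[Y\mid\mathcal E]\le2\lambda n=\beta n/72$. By Markov's inequality,
$$\Pr[Y>\beta n/18\mid\mathcal E]\le1/4.\tag{3}$$

Let $D$ be the set of levels $i\notin U$ at which row $\tau_i$ of $G_i$ differs from $x_i(j,\tau)$ in some column of $V_{j_i}$. This set is determined by $(j,\tau,J,U,\ell_U)$.

Condition on these data, but not on $\mathcal E$. A level outside $U$ lies in $S$ with probability $1/3$, and its column $\ell_i$ is uniform in $V_{j_i}$. All these choices are independent. Each level of $D$ therefore contributes to $Y$ independently, with probability at least $1/9$. The Chernoff bound gives
$$\Pr[\,|D|\ge\beta n\text{ and }Y\le\beta n/18\,]\le e^{-\beta n/72}\le\Pr[\mathcal E]/4.$$
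Together with (3), this yields
$$\Pr[\mathcal E]\le2\Pr[\,\mathcal E\text{ and }|D|<\beta n\,].\tag{4}$$

**Step 3: counting distinct labels.** Fix all random choices except $\tau_W$, and consider the values of $\tau_W$ for which $\mathcal E$ holds. For each such value, the two present pairs carry the same label, by test 0.

Apply test 1 to the members with bits $s$, and test 2 to those with bits $s'$. Their supports avoid $W$. Since the two states agree on $Z$, the union of the supports is $S\cup Z$. Thus the tag and all records outside $W$ are the same for all these values of $\tau_W$. By (a), the map $\tau_W\mapsto x_W$ is injective on them.

Fix $F\subseteq W$, and count those $\tau_W$ that also satisfy $D\cap W=F$. For $i\in W$, let $a_{i,v}$ and $b_{i,v}$ be the multiplicities that define $\mathrm{fit}(G_i,j_i)$. If we prescribe the value $v_i$ of the record $x_i$ for every $i\in W\setminus F$, there are at most
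$$z^{|F|}\prod_{i\in W\setminus F}a_{i,v_i}\ \text{ choices of }\tau_W
\qquad\text{and}\qquad
z^{|F|}\prod_{i\in W\setminus F}b_{i,v_i}\ \text{ choices of }x_W.$$
By injectivity, both numbers bound our count for these values, and so does their geometric mean. Summing over the values $v_i$ gives
$$\Pr_{\tau_W}[\,\mathcal E\text{ and }D\cap W=F\,]\le\prod_{i\in W\setminus F}\mathrm{fit}(G_i,j_i).$$

The tables $G_i$ do not depend on the flags on $W$. By Lemma 3, averaging over these flags bounds the right side by $(1-\kappa)^{|W\setminus F|}$.

Finally, $\beta^{|F|-\beta n}\ge1$ whenever $|F|<\beta n$. Therefore
$$\Pr[\,\mathcal E\text{ and }|D|<\beta n\,]
\le\mathbb E_W\sum_{F\subseteq W}\beta^{|F|-\beta n}(1-\kappa)^{|W\setminus F|}
=\beta^{-\beta n}\,\mathbb E_W(1-\kappa+\beta)^{|W|}
=\theta^n .$$
With (4), this proves (1). All three terms of (1) decay exponentially in $n\ge m/2$, at rates that depend only on $\kappa$. Hence $\delta\le2^{-\eta m}$ for a suitable $\eta\in(0,1/2]$ and all $m\ge m_0$. ∎
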